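\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ $\square$\medskip}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title{\textbf{Long-time dynamics and stability of peakons for the periodic Degasperis-Procesi equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Degasperis-Procesi equation is integrable, but its solutions can form shocks, which break the conservation laws. We prove that on the circle integrability is recovered in the long run: every entropy solution with $L^2$ data converges uniformly to a single isospectral set of waves whose momentum density has one sign. We also prove that the periodic peakons are orbitally stable under all small $L^2$ perturbations, with no sign condition and beyond wave breaking. Both results hold for the reduced Ostrovsky equation as well. Its peaked wave, known to be linearly unstable in $L^2$, is therefore nonlinearly stable in that space.
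\end{abstract}

\section{Introduction}

The Degasperis-Procesi (DP) equation
\begin{equation}
y_t+uy_x+3u_xy=0,\qquad y=u-u_{xx}, \label{DP}
\end{equation}
was singled out in \cite{DP} by a test of asymptotic integrability. Like the Camassa-Holm (CH) equation \cite{CH}, it models shallow water waves of moderate amplitude \cite{CL}. We study it on the circle $\T=\mathbb{R}/L\mathbb{Z}$, with an arbitrary period $L>0$. Degasperis, Holm and Hone \cite{DHH} found that its smooth solutions preserve the spectrum of
\begin{equation}
\psi_{xxx}-\psi_x=zy\psi. \label{spec}
\end{equation}
We write $\Delta(z;u)$ for the trace of the monodromy matrix of (\ref{spec}). This is an entire function of $z$. We shall see that it makes sense for every bounded $u$ and determines all Floquet multipliers.

Equation (\ref{DP}) is a Burgers equation with a nonlocal source,
\begin{equation}
u_t+\left(\tfrac12u^2+P\right)_x=0,\qquad P-P_{xx}=\tfrac32u^2. \label{cons}
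\end{equation}
Its smooth solutions may break, and they then continue as entropy solutions with shocks \cite{CK1,CK2,Lu}. Let $\varphi$ be the periodic function given by
\[
\varphi(x)=\frac{\cosh(x-L/2)}{\cosh(L/2)},\qquad 0\le x\le L.
\]
Two explicit entropy solutions are the periodic peakon $c\varphi(x-ct)$ and the periodic shock wave $\varphi'(x)/t$ of \cite{ELY}.

With $v=(4-\partial_x^2)^{-1}u$, the basic invariants of smooth solutions are
\[
E_1(u)=\int u\,dx,\qquad E_2(u)=\int u(u-3v)\,dx,\qquad E_3(u)=\int u^3\,dx.
\]
Since $\frac14\|u\|_{L^2}^2\le E_2(u)\le\|u\|_{L^2}^2$, the energy space is $L^2$. Shocks preserve $E_1$, but they dissipate $E_2$ and change $E_3$ and $\Delta$.

The CH peakons are stable in the whole energy space, both on the line \cite{CS} and on the circle \cite{Le}. For the DP equation on the line, Lin and Liu \cite{LL} proved orbital stability under the assumption $y\ge0$. Under the same assumption, Kabakouala \cite{Ka} treated trains of peakons and Molinet \cite{Mo} proved asymptotic stability. Khorbatly and Molinet \cite{KM} allowed $y$ to be negative on a left half-line and positive on the rest. By a recent theorem of Luo, Ye and Yin \cite{LYY}, these sign patterns, together with $y\le0$, are exactly those for which smooth solutions do not break. Thus these stability results stop where shocks begin. On the circle, Coclite and Karlsen \cite{CK2} proved well-posedness for entropy solutions and began the study of their large-time behavior. Brandolese \cite{Br} showed, for $L=1$, that a nonzero global strong solution never vanishes.

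We address two questions. What becomes of a solution after it breaks? Is the peakon stable under perturbations that make it break? Let
\[
\K=\{u\in L^2(\T):\ u-u_{xx}\ge0\ \text{ or }\ u-u_{xx}\le0\ \text{ in }\mathcal{D}'(\T)\}.
\]
The first theorem shows that the sign condition assumed in \cite{LL} is produced by the dynamics itself.

\begin{theorem}[Convergence]\label{th1}
Let $u$ be the entropy solution of (\ref{cons}) with arbitrary initial value $u_0\in L^2(\T)$.

(i) As $t\to\infty$, $\Delta(\cdot\,;u(t))$ converges locally uniformly to an entire function $\Delta_\infty$. The isospectral set
\[
\mathcal{I}=\{w\in\K:\ E_1(w)=E_1(u_0),\ \Delta(\cdot\,;w)=\Delta_\infty\}
\]
is nonempty, invariant under the flow and compact in $C(\T)$, and
\[
\lim_{t\to\infty}\ \inf_{w\in\mathcal{I}}\|u(t)-w\|_{L^\infty}=0.
\]

(ii) $E_2(u(t))$ is constant on $[0,\infty)$ if and only if $u_0\in\K$. Moreover, $\K$ is the smallest closed subset of $L^2(\T)$ that attracts every solution.

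(iii) If $E_1(u_0)=0$, then $\|u(t)\|_{L^\infty}\le C/t$ for all $t>0$, where $C$ depends only on $L$.
\end{theorem}

\begin{theorem}[Stability]\label{th2}
There are $\varepsilon_0,C>0$, depending only on $L$, with the following property. If $c>0$, $0<\varepsilon\le\varepsilon_0$ and
\[
\|u_0-c\varphi\|_{L^2}\le c\,\varepsilon,
\]
then the entropy solution of (\ref{cons}) with initial value $u_0$ satisfies
\[
\sup_{t\ge0}\ \inf_{\xi\in\T}\|u(t)-c\varphi(\cdot-\xi)\|_{L^2}\le Cc\,\varepsilon^{1/4}.
\]
For $t\ge2/c$ one can take for $\xi$ the maximum point of $v(t,\cdot)$, and then also $\|u(t)-c\varphi(\cdot-\xi)\|_{L^\infty}\le Cc\,\varepsilon^{1/6}$.
\end{theorem}

\begin{remark}
Theorem \ref{th1} needs no smallness, regularity or spectral assumption. The rate in (iii) is attained by $\varphi'(x)/t$. The substitution $u(t,x)\mapsto u(t,x-\kappa t)+\kappa$ carries (i) and (ii) over to the DP equation with the linear dispersion term $3\kappa u_x$, with $y+\kappa$ in place of $y$.
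\end{remark}

The short-wave limit of (\ref{DP}) is the reduced Ostrovsky equation
\begin{equation}
(u_t+uu_x)_x=3u,\qquad \int_\T u\,dx=0, \label{OH}
\end{equation}
where the coefficient $3$ is a normalization. The role of the sign of $1-u_{xx}$ in its wave breaking was pointed out in \cite{GHJ}. Its highest traveling wave has the peaked profile $U(x)=\frac1{12}L^2-\frac12x(L-x)$, $0\le x\le L$. Geyer and Pelinovsky \cite{GP1,GP2} proved that this wave is linearly and spectrally unstable in $L^2$, and left its nonlinear instability open. In $L^2$ the answer is negative.

\begin{theorem}\label{th3}
Parts (i) and (ii) of Theorem \ref{th1} hold for (\ref{OH}), with $\K$ the set of $u$ of zero mean such that $u_{xx}\le1$, and with (\ref{spec}) replaced by $\psi_{xxx}=z(1-u_{xx})\psi$. Moreover, there are $\varepsilon_0,C>0$ such that, if $u_0$ has zero mean and $\|u_0-U\|_{L^2}\le\varepsilon\le\varepsilon_0$, then the entropy solution satisfies
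\[
\sup_{t\ge0}\ \inf_{\xi\in\T}\|u(t)-U(\cdot-\xi)\|_{L^2}\le C\varepsilon^{1/4}.
\]
\end{theorem}

To prove Theorem \ref{th1}, we write the Lax pair in a gauge that contains no derivative of $u$. Its curvature is then a measure carried by the shocks, so the total variation of $\Delta$ in time is bounded by the energy loss. As in LaSalle's principle, limit solutions do not dissipate. The difficulty is that they are only known to be Lipschitz. Their momentum is a distribution which need not have a sign on any interval, so the usual breaking arguments do not apply. The key observation is that, along characteristics, the \emph{time} part of the Lax pair has nonnegative off-diagonal entries whatever the sign of $y$. A Perron-Frobenius argument then gives a positive increasing solution of (\ref{spec}) for every $z>0$, and the limit $z\to\infty$ yields $y\ge0$.

For Theorem \ref{th2} we take from \cite{LL} the idea of combining $E_2$, $E_3$ and $\max v$. The natural combination of $E_2$ and $E_3$ has two defects outside $\K$. It is not coercive at the crest, and it increases at a shock that runs faster than the wave. We subtract from it a local term which measures the part of the profile lying above the front face of the peakon. The result is a Liapunov function, up to a small multiple of the dissipation. It gives no control of the mass that collects at the crest, but that mass is controlled by the decrease of $E_2$.

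Section 2 collects the facts needed about entropy solutions. Theorems \ref{th1}, \ref{th2} and \ref{th3} are proved in Sections 3, 4 and 5.

\bigskip
\noindent\textit{Notation.} Integrals in $x$ without limits are over $\T$, and $*$ is convolution on $\T$. We write $a_+=\max\{a,0\}$, $\delta_0$ for the Dirac mass at $0$, and $\omega=\tanh(L/2)$. Thus $\varphi-\varphi''=2\omega\delta_0$ and $P=\frac3{4\omega}\varphi*u^2$.

\section{Preliminaries}

An \emph{entropy solution} of (\ref{cons}) is a function $u\in C([0,\infty);L^2(\T))$, locally bounded for $t>0$, such that for every $k\in\mathbb{R}$
\[
\partial_t|u-k|+\partial_x\left(\tfrac12(u+k)|u-k|\right)\le\operatorname{sgn}(u-k)F\qquad(t>0),
\]
where $F=-P_x$. This class is invariant under $u\mapsto-u(t,-x)$ and under the scaling $u\mapsto\lambda u(\lambda t,x)$, $\lambda>0$. We first recall the classical theory for a given source $F$.

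\begin{lemma}\label{burgers}
\cite{Kr,Vo,Da} Let $F$ be continuous on $[0,T]\times\T$ with $F_x$ bounded. For bounded data, $u_t+(u^2/2)_x=F$ has a unique entropy solution. It has the following properties.

(i) $\|u(t)\|_{L^\infty}\le\|u_0\|_{L^\infty}+\int_0^t\|F\|_{L^\infty}$, and two solutions satisfy
\[
\|u(t)-\tilde u(t)\|_{L^1}\le\|u_0-\tilde u_0\|_{L^1}+\int_0^t\|F-\tilde F\|_{L^1}.
\]

(ii) $u_x\le1/t+\|(F_x)_+\|_{L^\infty}^{1/2}$. Hence, for $t>0$, $u$ is locally of bounded variation and is locally Lipschitz in $t$ with values in $L^1$.

(iii) Let $u^->u^+$ be the traces of $u$ on its shock curves, and let $\nu$ be the measure $\frac12(u^--k)_+(k-u^+)_+\,dk\,dt$ on these curves. Let $\eta(k,\zeta)$ and $\Theta(k,\zeta)$ be $C^1$, with $\Theta_k=k\eta_k$ and $\eta_k$ locally Lipschitz. If $\zeta(t,x)$ is a locally Lipschitz vector function, then for $t>0$
\begin{equation}
\partial_t\eta(u,\zeta)+\partial_x\Theta(u,\zeta)=\eta_kF+\eta_\zeta\cdot\zeta_t+\Theta_\zeta\cdot\zeta_x-\int\eta_{kk}(k,\zeta)\,\nu(dk). \label{chain}
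\end{equation}
\end{lemma}

Here (ii) is Oleinik's estimate, given by the maximum principle for the viscous approximations, and (iii) is Vol'pert's chain rule.

If $w_x\le K$ on $\T$, comparison of $w(x)$ with its averages over $[x-h,x]$ and $[x,x+h]$ gives $|w(x)|\le\|w\|_{L^1}/h+Kh/2$ for $0<h\le L$. Therefore
\begin{equation}
\|w\|_{L^\infty}^2\le C\|w\|_{L^1}\left(K+\|w\|_{L^1}\right). \label{interp}
\end{equation}
The next lemma is a version of the well-posedness theory of \cite{CK1,CK2}. We include the proof because we need constants that depend only on the $L^2$ norm.

\begin{lemma}\label{wp}
Every $u_0\in L^2(\T)$ generates a unique entropy solution of (\ref{cons}). It conserves $E_1$ and satisfies
\begin{equation}
v_t=-\tfrac13P_x,\qquad \big[E_2\big]_{t_1}^{t_2}=-2\int_{t_1<t<t_2}d\nu,\qquad \big[E_3\big]_{t_1}^{t_2}=-6\int_{t_1<t<t_2}k\,d\nu \label{laws}
\end{equation}
for $0<t_1<t_2$. With $C$ depending only on $L$ and the $L^2$ norms of the data,
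\begin{gather}
\|u(t)\|_{L^\infty}\le C(1+t^{-1/2}),\qquad u_x\le C(1+t^{-1}), \label{ole}\\
\|u(t)-\tilde u(t)\|_{L^1}\le Ce^{Ct}\|u_0-\tilde u_0\|_{L^1}. \label{L1}
\end{gather}
\end{lemma}

\begin{proof}
Let $u_0$ be bounded. We have
\begin{equation}
\|P_x-\tilde P_x\|_{L^\infty}\le C(\|u\|_{L^\infty}+\|\tilde u\|_{L^\infty})\|u-\tilde u\|_{L^1}, \label{Plip}
\end{equation}
so Lemma \ref{burgers}(i) and a contraction in $C([0,T];L^1)$ give a unique local bounded solution. The first identity in (\ref{laws}) holds because $\frac12u^2+P=\frac13(4P-P_{xx})$. The others follow from (\ref{chain}) with $\eta=k^2$ and $\eta=k^3$, since $\frac d{dt}\int uv=-\frac23\int uP_x$ and $\int u^2P_x=0$. Thus $\|u\|_{L^2}$ and $\|P_x\|_{L^\infty}$ stay bounded, and the solution is global.

Let $N=\sup_{0<t\le T}\|u(t)\|_{L^\infty}/(1+t^{-1/2})$. As $-P_{xx}\le\frac32u^2$, Lemma \ref{burgers}(ii) on $[t/2,t]$ gives $u_x\le C(1+N)(1+t^{-1})$. By (\ref{interp}), $N^2\le C(1+N)$. This proves (\ref{ole}), and (\ref{L1}) follows from (\ref{Plip}) and Gronwall's inequality.

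For $u_0\in L^2$ we approximate by bounded data. The limit is continuous in $L^2$ at $t=0$, because it is weakly continuous and $E_2(u(t))\le E_2(u_0)$. Uniqueness follows from (\ref{L1}), applied from a time $\tau\downarrow0$.
\end{proof}

A point $u_0$ is called \emph{recurrent} if $u(t_n)\to u_0$ in $L^2$ for some $t_n\to\infty$.

\begin{lemma}\label{cone}
If $u_0\in\K$, then $u(t)\in\K$ for all $t$, $|u_x|\le|u|\le|E_1|/2\omega$, and $E_2$ is constant. Recurrent points are dense in $\K$.
\end{lemma}

\begin{proof}
By symmetry let $y_0\ge0$. The bounds hold for every element of $\K$, since $u=\varphi*y/2\omega$ and $|\varphi'|\le\varphi\le1$. The multipeakon $u=\sum_{j=1}^nb_j\varphi(x-q_j)$, with $b_j>0$ and distinct $q_j$, is a Lipschitz solution if
\[
\dot q_i=u(t,q_i),\qquad \dot b_i=-2b_i\beta_i,\qquad \beta_i=\sum_{j\ne i}b_j\varphi'(q_i-q_j);
\]
cf.\ \cite{DHH}. The sum $\sum b_j$ is constant and $u_x$ is bounded. Hence the $q_j$ never collide, and this flow is complete. Its divergence is $-\sum\beta_i$, so it preserves the measure $\prod b_j^{-1/2}\,db\,dq$, which is finite on $\{\sum b_j<R\}$. By Poincar\'e's theorem almost every multipeakon is recurrent. Multipeakons are dense in $\{y\ge0\}$ in the uniform norm, and all assertions follow from this and (\ref{L1}).
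\end{proof}

\section{Proof of convergence}

For $z\ne0$ put $a=zu$ and
\begin{gather*}
A=\begin{pmatrix}-a&1&0\\ \frac12-\frac32a^2&2a&1\\ a^3&\frac12-\frac32a^2&-a\end{pmatrix},\qquad
S=\begin{pmatrix}1&0&0\\ a&1&0\\ a_x-\frac12a^2&-a&1\end{pmatrix},\\
B=\frac1z\begin{pmatrix}\frac12(a^2-1)&0&1\\ a^3-z^2P_x&-a^2&0\\ \frac14-\frac34a^4-z^2P&a^3+z^2P_x&\frac12(a^2-1)\end{pmatrix}.
\end{gather*}
For Lipschitz $u$, the substitution
\begin{equation}
\Phi=S\Psi,\qquad \Psi=\left(\psi,\ \psi_x,\ \psi_{xx}-\tfrac12\psi\right)^{\top} \label{gauge}
\end{equation}
turns (\ref{spec}) into $\Phi_x=A\Phi$. For any bounded $u$ we may therefore define $\Delta(z;u)=\tr T(L)$, where $T_x=AT$ and $T(0)=I$. This is entire in $z$ and continuous in $u$ for the $L^3$ norm. We have $\tr A=0$ and $A(-z)=-JA(z)^\top J$, where $J$ is antidiagonal with entries $1,-1,1$. Hence the Floquet multipliers are the roots of $\mu^3-\Delta(z)\mu^2+\Delta(-z)\mu-1$.

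\begin{lemma}\label{drift}
Every entropy solution satisfies
\begin{equation}
A_t-B_x+[A,B]=-\int(\partial_u^2A)(k)\,\nu(dk)\qquad(t>0). \label{curv}
\end{equation}
Moreover, for $0<t_1<t_2$,
\[
|\Delta(z;u(t_2))-\Delta(z;u(t_1))|\le C\big(E_2(u(t_1))-E_2(u(t_2))\big),
\]
where $C$ depends only on $L$ and on bounds for $|z|$ and $\sup_{[t_1,t_2]}\|u\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Regard $A$ and $B$ as polynomials in $u,P,P_x$. Direct computation gives
\[
\partial_uB=-u\,\partial_uA,\qquad [A,B]=P_x\,\partial_uA+P_x\,\partial_PB+\left(P-\tfrac32u^2\right)\partial_{P_x}B.
\]
So (\ref{curv}) is (\ref{chain}) with $\eta=A$, $\Theta=-B$ and $\zeta=(P,P_x)$.

The matrix $T(t,x)$ is locally Lipschitz for $t>0$. So is the monodromy based at $x$, namely $\Omega=T(t,x)T(t,L)T(t,x)^{-1}$. It is periodic and satisfies $\Omega_x=[A,\Omega]$. By variation of constants,
\[
T(t+h,L)-T(t,L)=\int_0^LT(t+h,L)T(t+h,x)^{-1}\big(A(t+h,x)-A(t,x)\big)T(t,x)\,dx.
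\]
Take the trace and divide by $h$. The difference quotients of $A$ converge weakly to the measure $A_t$, and the other factors converge uniformly. Thus $\frac d{dt}\Delta=\int\tr(\Omega A_t)$ in the sense of distributions. Integration by parts gives
\[
\int\tr\big(\Omega(B_x-[A,B])\big)=-\int\tr\big([A,\Omega]B+\Omega[A,B]\big)=0.
\]
Only the right side of (\ref{curv}) remains, and (\ref{laws}) completes the proof.
\end{proof}

We next study a solution that is bounded and uniformly Lipschitz on $[0,\infty)\times\T$. Its characteristics are defined by $q_t=u(t,q)$, $q(0,\alpha)=\alpha\in\mathbb{R}$. The map $q(t,\cdot)$ is increasing and bi-Lipschitz, and it commutes with translation by $L$. So any two characteristics stay at a bounded distance.

The equation $q_{tt}=-P_x(t,q)$ holds for almost every $\alpha$, and then for all $\alpha$ by continuity. Call a characteristic \emph{regular} if $u(0,\cdot)$ is differentiable at $\alpha$. Since $P_{xx}$ is continuous, we may differentiate at such a point to get $q_{\alpha tt}=-P_{xx}q_\alpha$. Hence $u_x=q_{\alpha t}/q_\alpha$ exists along the whole curve, and
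\begin{equation}
\dot u=-P_x,\qquad \dot u_x=-u_x^2-P_{xx}, \label{ricc}
\end{equation}
where the dot denotes the derivative along the curve.

The next lemma extends the Liouville theorem of \cite{Br} to Lipschitz solutions and to all periods. It uses exponentially weighted monotone quantities, in the manner of \cite{Mc,LYY}.

\begin{lemma}\label{nozero}
If $u$ is a bounded, uniformly Lipschitz solution on $[0,\infty)\times\T$, then either $u\equiv0$ or $\inf|u|>0$.
\end{lemma}

\begin{proof}
The functions $g_\pm=2u\pm u_x-6v\mp3v_x$ are bounded and satisfy $(2\mp\partial_x)g_\pm=y$. From (\ref{ricc}), $v_t=-P_x/3$ and $v_{xx}=4v-u$ we obtain, on each regular characteristic,
\begin{equation}
\frac d{dt}\left(e^{\mp2q}g_\pm\right)=\mp e^{\mp2q}(u\pm u_x)^2. \label{mono}
\end{equation}

Suppose that one characteristic, and hence every one, is unbounded above. Then $e^{-2q}g_+$ is nonincreasing and tends to $0$ along a sequence $t_n\to\infty$. So $g_+\ge0$, and
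\[
u+u_x=g_++(1-\partial_x)^{-1}g_+\ge0.
\]
Thus $e^xu$ is nondecreasing in $x$. By periodicity $u\ge0$ and $\min_xu\ge e^{-L}\max_xu\ge e^{-L}E_1/L$, which gives the assertion. The case of characteristics that are unbounded below is symmetric.

If the characteristics are bounded, (\ref{mono}) gives $\int_0^\infty(u^2+u_x^2)\,dt<\infty$ on a regular one. Since $\dot u_x=-u_x^2+\frac32u^2-P$ and $u_x$ is bounded, $\int_0^\infty P\,dt<\infty$. But $P\ge E_2/C$, and $E_2$ is constant because there are no shocks. Hence $u\equiv0$.
\end{proof}

We shall use the following standard form of the Perron-Frobenius theorem; cf.\ \cite{Bi}.

\begin{lemma}\label{perron}
Let $\mathcal{N}(t)$, $t\le0$, be a bounded continuous $3\times3$ matrix with nonnegative off-diagonal entries, and let $\mathcal{N}_{21},\mathcal{N}_{32},\mathcal{N}_{13}$ be bounded away from zero. Then $\dot\Psi=\mathcal{N}\Psi$ has a solution with $\Psi_i(t)\ge\gamma|\Psi(t)|>0$ for all $i$ and $t\le0$, where $\gamma$ depends only on these bounds. Every solution $\tilde\Psi$ with $\liminf_{t\to-\infty}|\tilde\Psi|/|\Psi|<\infty$ is a multiple of $\Psi$.
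\end{lemma}

\begin{proof}
Forward propagators have nonnegative entries, and those over unit time have all entries in a fixed interval $[1/C,C]$. We obtain $\Psi$ as a limit point of the solutions that start from $(1,1,1)^\top$ at $t=-n$, normalized at $t=0$. The three ratios $\tilde\Psi_i/\Psi_i$ at any time are convex combinations of the ratios at any earlier time. Over unit time the weights are bounded away from zero, so the oscillation of the ratios contracts by a fixed factor. The oscillation is bounded along a sequence $t_n\to-\infty$, and therefore it vanishes.
\end{proof}

The next lemma is the main step in the proof of Theorem \ref{th1}.

\begin{lemma}\label{rigid}
If an entropy solution has constant $E_2$ on $[0,\infty)$, then $u_0\in\K$.
\end{lemma}

\begin{proof}
By (\ref{laws}) there are no shocks, so the entropy inequalities are equalities. Hence $u(t_1-t,-x)$ is also an entropy solution for $0\le t<t_1$, and (\ref{ole}) with $t_1\to\infty$ bounds $u_x$ from below. Thus $u$ is bounded and uniformly Lipschitz for $t\ge\tau$, for each $\tau>0$. As $\K$ is closed, we may assume that this holds for $t\ge0$. By Lemma \ref{nozero} and symmetry, we may assume $\inf u>0$. Replacing $u$ by $u(-t,-x)$, we obtain such a solution on $t\le0$.

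Fix $z>0$. The right side of (\ref{curv}) vanishes, so the system $\Phi_x=A\Phi$, $\Phi_t=B\Phi$ has a three-dimensional space of $C^1$ solutions on $(-\infty,0]\times\mathbb{R}$. On a regular characteristic, (\ref{ricc}) gives $\dot S+S\mathcal{N}=(B+uA)S$, where
\[
\mathcal{N}=\begin{pmatrix}u_x-\frac1{2z}&0&\frac1z\\ u&0&0\\ \frac1{4z}&u&-u_x-\frac1{2z}\end{pmatrix}.
\]
Hence $\Psi=S^{-1}\Phi$ solves $\dot\Psi=\mathcal{N}\Psi$. Lemma \ref{perron} applies, and it selects a solution $\Phi$ for each regular characteristic.

We claim that these solutions are all proportional. Let $\Phi^1,\Phi^2$ be selected by $q^1,q^2$. The matrices $A,S,S^{-1}$ and the distance $|q^1-q^2|$ are bounded. So for any solution $\Phi$, the sizes of $\Phi$ and $S^{-1}\Phi$ on the two curves are all comparable, uniformly in $t$. After exchanging the indices if necessary, we have $|\Phi^2|\le C|\Phi^1|$ on $q^1$ along a sequence $t_n\to-\infty$. The claim follows from Lemma \ref{perron}.

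Let $\Phi$ be this common solution and $\psi$ its first component. On every regular characteristic the components of $\Psi$ have one sign, and $|\psi|\ge|\Phi|/C$. By density, $\psi$ vanishes nowhere. We may thus assume that $\psi>0$ and $\psi_x\ge0$ everywhere. The claim also shows that $\Phi(t,x+L)$ is a multiple of $\Phi(t,x)$.

At $t=0$, therefore, $f=\psi_x/\psi$ is nonnegative, periodic and Lipschitz. By (\ref{spec}),
\begin{equation}
zy=f''+\tfrac32(f^2)'+f^3-f. \label{miura}
\end{equation}
Integration gives $\int f^3=\int f+zE_1$, so $\|f\|_{L^3}\le Cz^{1/3}$ for $z\ge1$. Pair (\ref{miura}) with a smooth $\chi\ge0$ and drop the term $\int f^3\chi\ge0$. We get
\[
\langle y,\chi\rangle\ge-C_\chi z^{-1}\left(\|f\|_{L^1}+\|f\|_{L^2}^2\right)\ge-C_\chi z^{-1/3}.
\]
Letting $z\to\infty$ shows that $y\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
(i) Since $E_2(u(t))$ decreases to a limit, $\Delta_\infty$ exists by Lemma \ref{drift} and (\ref{ole}). The orbit $\{u(t):t\ge1\}$ is bounded in $L^\infty\cap BV$, so it is precompact in $L^1$. Suppose that $t_n\to\infty$ and $u(t_n)\to w_0$ in $L^1$. By (\ref{L1}), the solution with initial value $w_0$ is $\lim u(t_n+t)$, and so its energy is constant. Lemma \ref{rigid} gives $w_0\in\K$, and hence $w_0\in\mathcal{I}$. As $w_0$ is Lipschitz, (\ref{interp}) shows that $u(t_n)\to w_0$ in $L^\infty$. Compactness and invariance of $\mathcal{I}$ follow from Lemmas \ref{cone} and \ref{drift}.

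(ii) The equivalence is given by Lemmas \ref{cone} and \ref{rigid}. By (i), $\K$ attracts every solution. A closed set that does so contains all recurrent points, so it contains $\K$.

(iii) If $E_1=0$, then $\mathcal{I}=\{0\}$. The $L^1$ closure of $\{u(1):E_1(u_0)=0,\ E_2(u_0)\le1\}$ is compact and bounded in $L^\infty$. On this set the energy after time $t$ is a continuous function that decreases to $0$ as $t\to\infty$. By Dini's theorem there is $t_0$ such that $E_2(u_0)\le1$ implies $E_2(u(t_0))\le\frac14$. By scaling, $E_2(u_0)\le\lambda^2$ implies $E_2(u(t_0/\lambda))\le\lambda^2/4$. Summing over dyadic levels, we find $E_2(u(t))\le t_0^2/t^2$ for all data of zero mean. Now (\ref{ole}), applied from time $1$, gives $\|u(2)\|_{L^\infty}\le C$ with $C$ depending only on $L$. Scaling completes the proof.
\end{proof}

\section{Proof of stability}

The peakon with the same mean as $u_0$ has speed $c(1+O(\varepsilon))$. After scaling this speed to $1$, we may assume that
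\[
E_1(u_0)=E_1(\varphi)=2\omega,\qquad \|u_0-\varphi\|_{L^2}\le\delta^3,\qquad \delta=C\varepsilon^{1/3}.
\]
Let $d(t)=\inf_{x_0}\|u(t,\cdot+x_0)-\varphi\|_{L^1}$. By (\ref{L1}), $d(t)\le C\delta^3$ for $t\le1$. Throughout this section we assume that $\delta$ is small and that
\begin{equation}
d(t)\le\delta\qquad\text{for }1\le t\le t_*. \label{boot}
\end{equation}
Our aim is to improve this to $d(t)\le\delta/2$. No constant will depend on $t_*$.

Let $G$ be the periodic Green function of $4-\partial_x^2$, and put $\theta=1-\varphi$ and $v_\varphi=G*\varphi$. On $(0,L)$ we have $\theta''=\theta-1$ and $\theta'^2=\omega^2-2\theta+\theta^2$. It follows that
\begin{equation}
\varphi^2=4\omega G+\frac{1-\omega^2}2,\qquad v_\varphi=\frac{3-\omega^2}{12}-\frac{\theta^2}6,\qquad \varphi-3v_\varphi=2\omega G. \label{ids}
\end{equation}
In particular $v_\varphi$ has its only maximum at $0$, with $v_\varphi''(0)=-\omega^2/3$. The last identity gives the periodic form of \cite[Lemma 3.1]{LL}:
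\begin{equation}
E_2(\varphi+w)-E_2(\varphi)=4\omega(G*w)(0)+E_2(w). \label{E2}
\end{equation}

\begin{lemma}\label{modul}
For $1\le t\le t_*$, $v(t,\cdot)$ attains its maximum $M(t)$ at a unique point $\xi(t)$, which is continuous in $t$. The functions $w=u(t,\cdot+\xi)-\varphi$ and $V=G*w$ satisfy $\int w=0$, $V'(0)=0$ and
\begin{equation}
\|w\|_{L^1}+\|V\|_{C^1}\le C\delta,\qquad \|w\|_{L^\infty}\le C\delta^{1/2},\qquad \|w\|_{L^2}^2\le C\delta^{3/2}. \label{small}
\end{equation}
At $t=1$ these bounds hold with $\delta^3$ in place of $\delta$. Moreover,
\begin{equation}
P(t,\xi)=\tfrac32-\omega^2+6V(0)+O(\delta^{3/2}),\qquad P_x(t,\xi)=-3M'(t)=O(\delta^{3/2}). \label{crest}
\end{equation}
\end{lemma}

\begin{proof}
Let $x_0$ realize $d(t)$. By (\ref{ole}) and (\ref{interp}), $v(t,\cdot+x_0)-v_\varphi$ is $O(d)$ in $C^1$ and $O(d^{1/2})$ in $W^{2,\infty}$. Hence $\xi$ is unique, and therefore continuous, and $\xi-x_0=O(d)$. Another use of (\ref{interp}) gives (\ref{small}). Next,
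\[
P(t,\xi)=\frac3{4\omega}\int\varphi(\varphi+w)^2,\qquad P_x(t,\xi)=-\frac3{4\omega}\int\varphi'(\varphi+w)^2.
\]
By (\ref{ids}), $\int\varphi^2w=4\omega V(0)$ and $\int(\varphi^2)'w=-4\omega V'(0)=0$. Together with $M'=v_t(t,\xi)$, this gives (\ref{crest}).
\end{proof}

We shall fix a large $K_1$, then a small $X_0$, then a large $K_2$, and finally take $\delta$ small. Put $X=x-\xi(t)\in[-L/2,L/2]$ and
\begin{gather*}
\sigma=K_2\delta^{3/2},\qquad \lambda(t)=1+\frac6{\omega^2}V(0)+\sigma,\\
p=u-\lambda,\qquad s=-\frac3\omega v_x,\qquad \rho=|s|+\delta^{1/2}.
\end{gather*}
Here $\lambda$ slightly exceeds the speed of the wave, and the Lipschitz function $s$ serves as a coordinate near the crest. We take $\delta$ so small that $\sigma\le\delta$. The constants in the $O$ terms then do not depend on $K_1$, $X_0$ or $K_2$. Since $V(0)=M-v_\varphi(0)$, Lemma \ref{modul} gives
\begin{equation}
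\lambda'=O(\delta^{3/2}),\qquad p=(w-\theta)(X)+O(\delta),\qquad s=\omega^{-1}(\theta\theta')(X)+O(\delta). \label{ps}
\end{equation}

\begin{lemma}\label{local}
For $|X|\le X_0$ we have $\omega/2\le s/X\le2\omega$, $p=O(\rho)$, and almost everywhere
\begin{align}
s_x&=\omega+\frac3\omega p+O(\rho^2),\qquad P_x=-\omega s+O(\rho^3), \label{loc1}\\
s_t+\lambda s_x&=\omega\sigma+\frac3{2\omega}(s^2-p^2)+O(\rho^3). \label{loc2}
\end{align}
\end{lemma}

\begin{proof}
We have $s=0$ at $X=0$, and $s_x=\frac3\omega(u-4v)=\omega+O(|X|+\delta^{1/2})$. This gives the bounds on $s/X$ and $p$, as well as $s=\omega X+O(\rho^2)$ and
\begin{equation}
v=M-\tfrac16s^2+O(\rho^3). \label{vM}
\end{equation}
The formula for $s_x$ follows. Next put $R=4\lambda v-\frac13P-\frac12\lambda^2$. By (\ref{laws}),
\begin{equation}
v_{xt}+\lambda v_{xx}=-\tfrac13(P-3\lambda v)_{xx}=\tfrac12p^2+R. \label{R}
\end{equation}
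From (\ref{ids}), (\ref{crest}) and the choice of $\lambda$,
\begin{equation}
R(t,\xi)=2V(0)-\frac{\omega^2}3(\lambda-1)+O(\delta^{3/2})=-\frac{\omega^2}3\sigma+O(\delta^{3/2}). \label{Rxi}
\end{equation}
As $P_{xx}$ is bounded, $R_x=O(\rho)$, and so $R=O(\rho^2)$. Integrating (\ref{R}) from $\xi$ gives $P_x=3\lambda v_x+O(\rho^3)$, which completes (\ref{loc1}). It also gives $R_x=3\lambda v_x+O(\rho^3)$. By (\ref{vM}), $R=R(t,\xi)-\frac12s^2+O(\rho^3)$, and (\ref{R}) becomes (\ref{loc2}).
\end{proof}

\begin{lemma}\label{barrier}
We have $p\le0$ at $t=1$, and $p\le2s_+$ for $1\le t\le t_*$.
\end{lemma}

\begin{proof}
Let $Z=\lambda+\max\{2s,-\sigma/2\}$. At $t=1$ we have $p\le C\delta^{3/2}-\sigma\le-\sigma/2$, so $u\le Z$. By (\ref{chain}),
\[
\frac d{dt}\int\tfrac12(u-Z)_+^2\le-\int(u-Z)_+\,W,\qquad W=Z_t+\tfrac12(u+Z)Z_x+P_x.
\]
It suffices to show that $W\ge0$ almost everywhere on $\{u>Z\}$. On this set $p>-\sigma/2$, so $|X|+\rho\le C\delta^{1/2}$ by (\ref{ps}). Where $s\le-\sigma/4$,
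\[
W=\lambda'+P_x\ge\tfrac14\omega\sigma-C\delta^{3/2}\ge0.
\]
Where $s>-\sigma/4$, we have $p+s\ge|p|+|s|-\frac32\sigma$, and
\begin{align*}
W&=\lambda'+2(s_t+\lambda s_x)+(p+2s)s_x+P_x\\
&\ge2\omega\sigma+\omega(p+s)-C\delta^{1/2}(|p|+|s|)-C\delta^{3/2}\ge0,
\end{align*}
provided that $K_2$ is large and $\delta$ is small.
\end{proof}

We now construct the Liapunov function. Define
\[
Y=s+\frac{s^2}{\omega^2}-K_1s^3\quad\text{for }0\le X\le X_0,\qquad Y=0\quad\text{elsewhere}.
\]
For small $X>0$ we have $\theta\theta'/\omega=\theta-\theta^2/\omega^2+O(X^3)$. By (\ref{ps}), if $K_1$ is large and $X_0$ is then small,
\begin{equation}
K_1s\le1,\qquad \tfrac12s\le Y\le2s,\qquad Y\le\theta(X)-X^3+C\delta\qquad(0\le X\le X_0). \label{Y}
\end{equation}
Outside this interval $p\le0$, by (\ref{ps}) and Lemma \ref{barrier}. Consequently
\begin{equation}
\{Y+p>0\}\subset\{0<X<X_1\},\qquad X_1=C\delta^{1/6}<X_0. \label{supp}
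\end{equation}
Put $\mathcal{E}=\frac12(E_2(u)-E_2(\varphi))$ and
\begin{gather*}
H=\mathcal{E}+\frac3{2\omega^3}\mathcal{E}^2-\frac16\big(E_3(u)-E_3(\varphi)\big),\qquad \Gamma(Y,p)=\frac16(Y+p)_+^2(2Y-p),\\
\Lambda(t)=H-\int\Gamma(Y,p)\,dx.
\end{gather*}
Note that
\begin{equation}
\Gamma_Y=Y(Y+p)_+,\qquad \Gamma_p=\tfrac12(Y-p)(Y+p)_+. \label{Gamma}
\end{equation}

\begin{lemma}\label{liap}
$\Lambda(t)\le CK_2\,\delta^{5/2}$ for $1\le t\le t_*$.
\end{lemma}

\begin{proof}
Apply (\ref{chain}) with $\zeta=(\lambda,Y)$, $\eta=-\Gamma(Y,k-\lambda)$, and the flux $\Theta$ that vanishes for $k\le\lambda-Y$. The jump of $Y$ at $X_0$ plays no role, by (\ref{supp}). We have $\eta_{kk}=(k-\lambda)\mathbf{1}_{k>\lambda-Y}$. The other terms on the right of (\ref{chain}) add up to $(Y+p)_+\Sigma$, where
\[
\Sigma=\tfrac12(Y-p)(\lambda'+P_x+YY_x)-Y(Y_t+\lambda Y_x).
\]

We claim that $\Sigma\le0$ where $Y+p>0$. On this set $|p|\le2s$, by (\ref{Y}) and Lemma \ref{barrier}. Since $K_1s\le1$, we have $Y=s+O(s^2)$, and Lemma \ref{local} gives
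\begin{align*}
\lambda'+P_x+YY_x&=\frac3\omega s(s+p)-4\omega K_1s^3+O(\rho^3),\\
Y_t+\lambda Y_x&=\omega\sigma+\frac3{2\omega}(s^2-p^2)+O(\rho^3).
\end{align*}
The cubic terms in $\Sigma$ cancel, and we are left with
\[
\Sigma\le-\omega\sigma Y-2\omega K_1(Y-p)s^3+Cs(s^3+\delta^{3/2}).
\]
If $p\le0$, then $Y-p\ge Y\ge s/2$, and $\Sigma\le0$ for large $K_1$ and $K_2$. If $p>0$, then $s\le C\delta^{1/2}$ by (\ref{ps}). In this case $\Sigma\le-\frac12\omega\sigma s+C(1+K_1)\delta^{3/2}s\le0$ for $K_2$ large in terms of $K_1$. This proves the claim.

By (\ref{E2}), $1+3\mathcal{E}/\omega^3\ge\lambda-\sigma$. So (\ref{laws}) gives $H(t)-H(1)\le\int(k-\lambda+\sigma)\,d\nu$, where the integral is over the time interval $(1,t)$. Adding the entropy identity and using $Y\ge0$, we obtain
\[
\Lambda(t)-\Lambda(1)\le\int\big((k-\lambda)\mathbf{1}_{k\le\lambda-Y}+\sigma\big)\,d\nu\le\sigma\big(\mathcal{E}(1)-\mathcal{E}(t)\big)\le C\sigma\delta.
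\]
At $t=1$ we have $p\le0$, so $\Gamma\ge0$ and $\Lambda(1)\le H(1)\le C\delta^3$.
\end{proof}

The constants $K_1,X_0,K_2$ are now fixed. To bound $\Lambda$ from below we need the second variation of $H$, on a space that allows $w$ to have a point mass at the crest. Let $\mathcal{H}$ be the Hilbert space of functions $V\in H^1(\T)\cap H^2_{\mathrm{loc}}(0,L)$ with $\int V=0$ and $\int_0^L\theta V''^2<\infty$. On it define
\[
Q(V)=\int_0^L\theta(4V-V'')^2\,dx-3\int(4V^2+V'^2)\,dx+\frac{12}\omega V(0)^2.
\]

\begin{lemma}\label{quad}
There is $\gamma>0$ such that for all $V\in\mathcal{H}$
\[
Q(V)\ge\gamma\min_{\alpha_1,\alpha_2}\int_0^L\theta\,(4V-V''-\alpha_1\varphi'-\alpha_2\varphi)^2\,dx.
\]
\end{lemma}

\begin{proof}
By the Cauchy-Schwarz inequality, $|V'|\le C\|V\|_{\mathcal{H}}(1+|\log\theta|)^{1/2}$. So $\mathcal{H}$ embeds compactly in $H^1$, and $Q$ is a compact perturbation of a coercive form. It is therefore enough to prove that $Q\ge0$ and that its null space lies in the span of
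\[
V_1=(\theta^2)'=-6v_\varphi',\qquad V_2=(\theta^2)''=-6v_\varphi''.
\]

We have $V_2(0)=2\omega^2$ and $4V_2-V_2''=-6\varphi+12\omega\delta_0$ on $\T$. For $V\in\mathcal{H}$, integration by parts gives $\int_0^L\theta\varphi(4V-V'')=3\int\varphi V-2\omega V(0)$. Hence the bilinear form of $Q$ satisfies
\[
Q(V_2,V)=-6\Big(3\int\varphi V-2\omega V(0)\Big)-3\Big(-6\int\varphi V+12\omega V(0)\Big)+24\omega V(0)=0.
\]
After subtracting a multiple of $V_2$, we may assume that $V(0)=0$. Put $g=\int_0^xV$, $h=g/\theta^2$ and $D=\theta\partial_x$.

Suppose first that $g\in C_c^\infty(0,L)$. From $\theta''=\theta-1$ we get
\[
(1-\partial_x^2)(\theta g'-2\theta'g)=\theta(4V-V'')-3V.
\]
Since $\theta g'-2\theta'g=\theta^2Dh$, it follows that
\[
Q(V)=\int_0^L\theta^2Dh\cdot\mathcal{B}g\,dx,\qquad \mathcal{B}=\partial_x(\partial_x^2-1)(\partial_x^2-4).
\]
We now use a case of Bol's classical covariance identity:
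\[
\mathcal{B}(\theta^2h)=\theta^{-3}D(D^2-\omega^2)(D^2-4\omega^2)h.
\]
To check it, put $S_0=\sinh\frac x2$ and $S_1=\sinh\frac{L-x}2$. Then $\theta=2S_0S_1/\cosh\frac L2$ and $D(S_0/S_1)=\omega S_0/S_1$. Both sides are operators of order five with leading coefficient $\theta^2$, and both annihilate $(S_0/S_1)^j$ for $j=0,\pm1,\pm2$. So they agree. As $D$ is skew-symmetric for the measure $dx/\theta$, we conclude that
\begin{equation}
Q(V)=\int_0^L\Big((D^3h)^2+5\omega^2(D^2h)^2+4\omega^4(Dh)^2\Big)\frac{dx}\theta\ge4\omega^4\int_0^L\theta h'^2\,dx. \label{sos}
\end{equation}

Such functions $V$ are dense in $\{V\in\mathcal{H}:V(0)=0\}$. Indeed, one truncates $V'$ to make it bounded, multiplies it by logarithmic cutoffs $\chi_n$ with $\int\theta\chi_n'^2\to0$, and mollifies. The conditions $\int_0^LV'=\int_0^LxV'=0$ are then restored with two fixed test functions. By Fatou's lemma, $Q(V)\ge4\omega^4\int\theta h'^2$ whenever $V(0)=0$. Thus $Q(V)\ge0$, and equality forces $h$ to be constant, that is, $V\in\mathbb{R}V_1$.
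\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix $t\in[1,t_*]$. We expand $H$, using (\ref{E2}) and $\int\varphi^2w=4\omega V(0)$. The linear terms cancel, and
\[
H=\tfrac12Q(V)-\tfrac16\int w^3+O(\delta^{5/2}).
\]
Write $w=w_1+w_2$ with $w_1=w_+\mathbf{1}_{|X|<X_1}$, and put $m=\int w_1\ge0$. By (\ref{Gamma}), $\Gamma$ is nondecreasing in $Y\ge0$. So (\ref{ps}) and (\ref{Y}) give, for $|X|<X_1$,
\[
\Gamma(Y,p)\le\Gamma(\theta+C\delta,p)\le\Gamma(\theta,w-\theta)+CX_1\delta(|w|+\delta).
\]
Here $\Gamma(\theta,w-\theta)=\frac12\theta w_1^2-\frac16w_1^3$, which is exactly the local contribution of $w_1$ to $H$.

In the nonlocal terms we replace $w_1$ by $m\delta_0$. That is, we put $\tilde V=G*w_2+mG\in\mathcal{H}$, so that $4\tilde V-\tilde V''=w_2$ on $(0,L)$. Since $G'$ has bounded variation, $\|\tilde V-V\|_{H^1}\le CX_1^{1/2}\delta$. As $w_1w_2=0$, we obtain
\begin{equation}
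\Lambda\ge\tfrac12Q(\tilde V)-\tfrac16\int w_2^3-C\delta^{2+1/12}. \label{lower}
\end{equation}
Decompose $w_2=r+\alpha_1\varphi'+\alpha_2\varphi$, with $r$ orthogonal to $\varphi'$ and $\varphi$ in $L^2(\theta\,dx)$. Then $|\alpha_1|+|\alpha_2|\le C\delta$. Since $w_2\le0$ for $|X|<X_1$,
\[
\int w_2^3\le\frac{C\delta^{1/2}}{X_1}\int\theta w_2^2\le C\delta^{1/3}\Big(\int\theta r^2+\delta^2\Big).
\]
Now (\ref{lower}) and Lemmas \ref{liap} and \ref{quad} give $\int\theta r^2\le C\delta^{2+1/12}$. Splitting the circle at $|X|=\delta$, we find
\[
\|r\|_{L^1}\le C\delta^{3/2}+C|\log\delta|^{1/2}\delta^{1+1/24}=o(\delta),
\]
where $o(\delta)$ refers to $\delta\to0$ and is uniform in $t$ and $u_0$.

It remains to estimate $m$, $\alpha_1$ and $\alpha_2$. The condition $\int w=0$ gives $m+2\omega\alpha_2=o(\delta)$. Hence, by (\ref{ids}),
\[
V(0)=mG(0)+\alpha_2v_\varphi(0)+o(\delta)=m\Big(\frac{1+\omega^2}{8\omega}-\frac{3-\omega^2}{24\omega}\Big)+o(\delta)=\frac\omega6m+o(\delta).
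\]
On the other hand, $E_2$ does not increase, so (\ref{E2}) gives $V(0)\le C\delta^3$. Since $m\ge0$, both $m$ and $\alpha_2$ are $o(\delta)$. Finally $0=V'(0)=\alpha_1v_\varphi''(0)+o(\delta)$, so $\alpha_1=o(\delta)$.

Thus $d(t)\le\|w\|_{L^1}\le\delta/2$ for small $\delta$. By continuity, (\ref{boot}) and (\ref{small}) hold for all $t\ge1$. For $t\le1$, (\ref{L1}) and (\ref{E2}) give $E_2(u(t,\cdot+t)-\varphi)\le C\delta^3$. Since $\delta=C\varepsilon^{1/3}$, the theorem follows.
\end{proof}

\section{The reduced Ostrovsky equation}

In this section all solutions have zero mean, and we redefine
\begin{gather*}
v=(-\partial_x^2)^{-1}u,\qquad P=3v,\qquad y=1-u_{xx},\\
E_2=\int u^2,\qquad E_3=\int(u^3+9uv),\\
\omega=\frac L2,\qquad \theta=\frac12x(L-x),\qquad \varphi=U=c_*-\theta,\qquad G=\frac\varphi L,
\end{gather*}
where $c_*=\omega^2/3$ is the speed of the peaked wave. Then (\ref{OH}) reads $u_t+(\frac12u^2+P)_x=0$, and entropy solutions are defined as in Section 2.

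\medskip
\begin{proof}[Proof of Theorem \ref{th3}]
We go through the points at which the form of $P$ was used.

\textit{Section 2.} The identities for $E_2$ and $E_3$ in (\ref{laws}) follow from $\int uP_x=0$ and $\frac d{dt}\int9uv=3\int u^2P_x$. The first identity is replaced by $v_t=-G'*(\frac12u^2+3v)$. Since $-P_{xx}=3u$ and $P$ is linear in $u$, the proofs of (\ref{ole}) and (\ref{L1}) apply. Elements of $\K$ satisfy $|u_x|\le\omega$. The rest of Lemma \ref{cone} holds with the same multipeakon equations and the same density, on the simplex $\sum b_j=1$.

\textit{Section 3.} Keep $S$, and take $\Psi=(\psi,\psi_x,\psi_{xx})^\top$ and
\begin{gather*}
A=\begin{pmatrix}-a&1&0\\ -\frac32a^2&2a&1\\ a^3+z&-\frac32a^2&-a\end{pmatrix},\qquad
\mathcal{N}=\begin{pmatrix}u_x&0&\frac1z\\ 1&0&0\\ 0&1&-u_x\end{pmatrix},\\
B=\frac1z\begin{pmatrix}\frac12a^2&0&1\\ a^3+z-z^2P_x&-a^2&0\\ -\frac34a^4&a^3+z+z^2P_x&\frac12a^2\end{pmatrix}.
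\end{gather*}
Then $\partial_uB=-u\,\partial_uA$ and $[A,B]=P_x\,\partial_uA-3u\,\partial_{P_x}B$, which gives Lemma \ref{drift}. Again (\ref{ricc}) implies $\dot S+S\mathcal{N}=(B+uA)S$. Lemma \ref{perron} applies to $\mathcal{N}$ directly, so Lemma \ref{nozero} is not needed. Equation (\ref{miura}) becomes $zy=f''+\frac32(f^2)'+f^3$, with $\int f^3=zL$. Lemma \ref{rigid} and parts (i) and (ii) of Theorem \ref{th1} follow.

\textit{Section 4.} No scaling is needed. Replace $1$ by $c_*$ in the definition of $\lambda$, and the term $\mathcal{E}$ by $c_*\mathcal{E}$ in that of $H$. We still have (\ref{E2}), together with $v_\varphi=v_\varphi(0)-\theta^2/6$ and $\theta'^2=\omega^2-2\theta$. The traveling wave equation $\varphi\varphi'+3v_\varphi'=c_*\varphi'$ gives
\[
M'=\frac1L\int\varphi'\left(\varphi w+3V+\tfrac12w^2\right)=-c_*V'(0)+O(\delta^{3/2})=O(\delta^{3/2}),
\]
so (\ref{ps}) holds. The exact relations $s_x=3u/\omega$ and $P_x=-\omega s$ give (\ref{loc1}) and (\ref{vM}). Next,
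\[
v_{xt}+\lambda v_{xx}=\tfrac12p^2+R,\qquad R=3v-\tfrac12\lambda^2-\frac{E_2}{2L}.
\]
For the exact wave and $\lambda=c_*$, $R$ vanishes at the crest. By (\ref{E2}), therefore,
\[
R(t,\xi)=2V(0)-c_*(\lambda-c_*)+O(\delta^{3/2})=-\frac{\omega^2}3\sigma+O(\delta^{3/2}),
\]
and (\ref{loc2}) follows from (\ref{vM}). Lemmas \ref{barrier} and \ref{liap} thus hold with the same proofs.

The linear terms of $H$ cancel by the traveling wave equation, and its expansion holds with
\[
Q(V)=\int_0^L\theta V''^2-3\int V'^2+\frac{12}\omega V(0)^2.
\]
Expand $V'=\sum_{n\ge1}W_n$ in Legendre polynomials on $(0,L)$, so that $-(\theta W_n')'=\frac12n(n+1)W_n$. Since $V(0)=\frac1L\int_0^L(x-\omega)V'$, the last term of $Q$ equals $2\|W_1\|_{L^2}^2$. Hence
\[
Q(V)=\sum_{n\ge3}\Big(\frac{n(n+1)}2-3\Big)\|W_n\|_{L^2}^2\ge\frac12\int_0^L\theta\,(V''-W_1'-W_2')^2.
\]
This replaces Lemma \ref{quad}, and the decomposition becomes $w_2=r+\alpha_1\varphi'+\alpha_2$. The last three relations in the proof of Theorem \ref{th2} now read
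\[
m+L\alpha_2=o(\delta),\qquad V(0)=\frac\omega6m+o(\delta),\qquad \frac{\omega^2}3\alpha_1=o(\delta),
\]
and we conclude as before.
\end{proof}

\begin{remark}
We close with three comments.

(1) Theorem \ref{th3} is consistent with the linear instability found in \cite{GP1,GP2}. The bound $C\varepsilon^{1/4}$ allows a perturbation of size $\varepsilon$ to be amplified by a factor that is unbounded as $\varepsilon\to0$. We do not claim that the exponent $1/4$ is optimal.

(2) The proof of Lemma \ref{rigid} finds the sign of $y$ without knowing beforehand that $y$ is a measure. Lemma \ref{rigid} is therefore also a regularity theorem: if an $L^2$ datum never loses energy, then its derivative has bounded variation.

(3) Theorem \ref{th1} reduces the long-time behavior of all entropy solutions to the conservative flow on the sets $\mathcal{I}$. By analogy with the CH equation \cite{CM}, one expects these sets to be tori on which the motion is almost periodic. We have not proved this, nor a rate of convergence when the mean is nonzero.
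\end{remark}

\end{document}
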